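\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[Upper Tail Rate Functions without Exact Solvability]{Upper Tail Rate Functions for Directed Polymers without Exact Solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Metric level large deviation principles for planar growth models are built from a point to point upper tail rate function. KPZ universality predicts that this function vanishes with exponent $3/2$, as it does for the directed landscape. We prove this for the continuum directed polymer in a Poisson environment, for every weight distribution with finite second moment $\sigma^2$. The rate of an excess $\epsilon$ is at least $\frac{4\sqrt2}{3}\sigma^{-2}\epsilon^{3/2}$, which is exactly the rate for the KPZ equation with the same noise variance, and it is at most an explicit multiple of this. The multiple tends to one for small weights, uniformly as $\epsilon\to0$. The estimates hold at finite times, down to the scale $t^{1/3}$. For semi-discrete polymers, whose shape function is unknown, we bound the rate function on both sides by explicit multiples of the Jensen--Varadhan entropy production, in every direction and with no curvature assumption. The proofs use neither exact formulas nor stationary measures.
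\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

We study a directed polymer in a Poisson environment with general weights, a positive temperature relative of Poisson last passage percolation (LPP). Let $\mu$ be a probability measure on $(0,\infty)$ with
\[
m:=\int w\,\mu(dw),\qquad \sigma^2:=\int w^2\,\mu(dw)<\infty .
\]
The environment $\omega$ is a Poisson process of points $(s,z,w)$ with intensity $ds\,dz\,\mu(dw)$. The three coordinates are time, position and weight. A \emph{chain} is a finite, possibly empty, sequence of points of $\omega$ with increasing times. With $q_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$, the partition function is
\begin{equation}\label{eq:Z}
Z(s,y;t,x):=\sum_{k\ge0}\ \sum_{s<s_1<\dots<s_k<t}\ \prod_{i=1}^k w_i\prod_{i=0}^{k}q_{s_{i+1}-s_i}(z_{i+1}-z_i),
\end{equation}
where the inner sum runs over chains, $(s_0,z_0)=(s,y)$ and $(s_{k+1},z_{k+1})=(t,x)$. This is the fundamental solution of the stochastic heat equation with multiplicative noise $\sum w\,\delta_{(s,z)}$. It belongs to the family of polymers in L\'evy noise studied in \cite{BL22,BCL23}. We set
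\[
h_t:=\log\frac{Z(0,0;t,0)}{q_t(0)},\qquad F:=\lim_{t\to\infty}\frac{\bE h_t}{t},\qquad \Lambda(p):=\lim_{t\to\infty}\frac1t\log\bE e^{ph_t}\quad(0\le p\le1).
\]
The limits exist by superadditivity. The quenched free energy is $F$ and the annealed one is $\Lambda(1)=m$. Our subject is the upper tail rate function
\begin{equation}\label{eq:J}
J(\epsilon):=-\lim_{t\to\infty}\frac1t\log\bP\big(h_t\ge(F+\epsilon)t\big).
\end{equation}

Point to point rate functions determine the upper tail of the whole random geometry. Das, Dauvergne and Vir\'ag \cite{DDV24} proved a large deviation principle for the directed landscape at the metric level, in which a path planted with excess density $\epsilon$ costs $\frac43\epsilon^{3/2}$ per unit time. Agarwal \cite{Aga25} obtained such a principle for LPP and polymers with general weights. There the cost of a planted path is the point to point rate function of the model. That function comes from a superadditive limit, and only its qualitative properties are established: convexity, continuity and strict monotonicity. The natural question is whether it resembles the rate function of the directed landscape.

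For exactly solvable models it does, and the rate can be computed \cite{Sep98,Joh00,GS13,Jan15}. In particular, for the KPZ equation with noise variance $\sigma^2$, Das and Tsai \cite{DT21} used a Fredholm determinant to extend Kardar's formula \cite{Kar87} to real moments:
\begin{equation}\label{eq:kpz}
\Lambda(p)-pF=\frac{\sigma^4p^3}{24},\qquad J(\epsilon)=\frac{4\sqrt2}{3}\,\frac{\epsilon^{3/2}}{\sigma^2}.
\end{equation}
KPZ exponents and tail bounds are also known for some non-solvable models with explicit product stationary measures \cite{BKS12,LNS23,LS23}. Without such a measure, recent progress includes differentiability of the shape function \cite{JRS26} and improved variance bounds \cite{BSS26}. We do not know of a published proof of the exponent $3/2$ in that setting.

We show that \eqref{eq:kpz} holds as an exact inequality for every $\mu$, and that the reverse inequality holds with a smaller, explicit variance. Define
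\begin{equation}\label{eq:sigmastar}
\sigma_*^2:=\max_{0<\tau\le\sigma^{-4}}\ \frac{e^{-8m\tau}}{1+2\sigma^2\sqrt\tau}\int\frac{w^2}{(1+w/\sqrt\tau)^2}\,\mu(dw)\ \in(0,\sigma^2).
\end{equation}

\begin{theorem}\label{thm:rate}
For every $\mu$ with $\sigma^2<\infty$ we have $\sigma_*^4/24\le m-F\le\sigma^4/24$. For $0<\epsilon<m-F$ the limit \eqref{eq:J} exists, and
\[
\frac{4\sqrt2}{3}\,\frac{\epsilon^{3/2}}{\sigma^2}\ \le\ J(\epsilon)\ \le\ \frac{4\sqrt2}{3}\,\frac{\epsilon^{3/2}}{\sigma_*^2}.
\]
\end{theorem}

If all weights are multiplied by $\beta$, then $\sigma_*/\sigma\to1$ as $\beta\to0$, as one sees by taking $\tau=1$. Hence the constant $4\sqrt2/3$ is optimal. The noise is fixed in the theorem, and $\epsilon$ may be arbitrarily small compared with it. This regime is not reached by weak noise convergence to the KPZ equation.

Theorem \ref{thm:rate} follows from a moment estimate that holds at finite times. Throughout, $c$ and $C$ are positive constants that depend only on $\mu$.

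\begin{theorem}\label{thm:mom}
For all $t\ge1$ and $p\in[0,1]$,
\[
\frac{\sigma_*^4}{24}\,p^3t-C\big(pt^{1/3}+p^2\sqrt t\big)\ \le\ \log\bE e^{p(h_t-Ft)}\ \le\ \frac{\sigma^4}{24}\,p^3t+2\sigma^2p^2\sqrt t .
\]
In particular $\sigma_*^4p^3/24\le\Lambda(p)-pF\le\sigma^4p^3/24$.
\end{theorem}

The estimate remains effective for $p$ of order $t^{-1/3}$, so it connects large deviations to typical fluctuations. Let $Q_0$ be the law of the polymer path $X$ from $(0,0)$ to $(t,0)$, defined in Section \ref{s:pre}.

\begin{corollary}\label{cor:fluct}
For $t\ge C$ and $C\le y\le ct^{2/3}$,
\[
e^{-Cy^{3/2}}\le\bP\big(h_t\ge Ft+yt^{1/3}\big)\le\exp\Big(-\frac{4\sqrt2}{3\sigma^2}\,y^{3/2}+\frac{16\,y}{\sigma^2t^{1/6}}\Big).
\]
Moreover, both $\Var h_t$ and $\sup_{s\le t}\bE Q_0|X_s|$ lie between $ct^{2/3}$ and $Ct^{2/3}$.
\end{corollary}

In the continuum the shape function is a parabola, by shear invariance. Our last result treats a model without this symmetry. Place independent rate one Poisson processes on $n$ copies of $\bR$, with i.i.d.\ weights of law $\mu$. A path starts on line $1$ at time $0$, jumps from line $i$ to line $i+1$ at time $t_i$, and ends on line $n$ at time $T$. Let
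\[
Z_n(T):=\int_{0<t_1<\dots<t_{n-1}<T}\ \prod_{\text{points on the path}}(1+w)\ dt_1\cdots dt_{n-1}.
\]
The shape function and its dual are
\[
g(\xi):=\lim_{n\to\infty}\frac1n\bE\log Z_n(n\xi),\qquad f(\lambda):=\sup_{\xi>0}\big(g(\xi)-\lambda\xi\big).
\]
For $y>g(\xi)$, the line $\lambda\mapsto y-\lambda\xi$ cuts a cap from the region above the graph of $f$. Denote its area and its width by
\[
\cA(\xi,y):=\int\big(y-\lambda\xi-f(\lambda)\big)_+d\lambda,\qquad \ell(\xi,y):=\big|\{\lambda:f(\lambda)<y-\lambda\xi\}\big| .
\]
The area between a chord and the flux is the production of quadratic entropy at a non-entropic shock. Entropy production is the large deviation cost in the theory of Jensen and Varadhan \cite{Jen00,Var04,QT21}. For $f(\lambda)=F+\lambda^2/2$ the cap of height $\epsilon$ has area $\frac{4\sqrt2}{3}\epsilon^{3/2}$, so the following is the analogue of Theorem \ref{thm:rate}.

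\begin{theorem}\label{thm:semi}
Let $\mu$ have bounded support, and put $\sigma_-^2:=\int w^2(1+w)^{-2}\mu(dw)$. For all $\xi>0$ and $y>g(\xi)$, the limit $J(\xi,y):=-\lim_n\frac1n\log\bP(Z_n(n\xi)\ge e^{ny})$ exists, and
\[
\min\Big(1,\frac{2\sigma^2}{\ell(\xi,y)}\Big)\frac{\cA(\xi,y)}{\sigma^2}\ \le\ J(\xi,y)\ \le\ \frac{\cA(\xi,y)}{\sigma_-^2}.
\]
\end{theorem}

We do not prove that $J(\epsilon)/\epsilon^{3/2}$ converges for fixed $\mu$. Our constants also degenerate at zero temperature, so LPP itself is not covered.

The proof compares two polymers with a common starting point. Moving the Poisson points in space preserves their law, and this lets us express the change of a joint moment, as the endpoints separate, through an attractive force between the polymers. In each environment the force is a bounded kernel integrated against a nonnegative flux, and planarity makes the total flux equal to one. We thus obtain a first order differential equation for the joint moment. Integrating it gives
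\[
\tfrac14\sigma_*^4\theta^3\le\Lambda(2\theta)-2\Lambda(\theta)\le\tfrac14\sigma^4\theta^3,
\]
and we sum over dyadic $\theta$.

Several ingredients have earlier sources. The flux identity is a form of the Karlin--McGregor formula \cite{KM59}. Shear invariance of Poisson environments is used as in \cite{BCK14}. Our inequality for disjoint chains rests on size biasing along a path, as in \cite{Bir04}; a different van den Berg--Kesten inequality for the KPZ equation is proved in \cite{GHZ25}. The bound of the variance by the displacement of the path parallels the identity of \cite{BQS11} for Brownian initial data, which was rederived by Gaussian integration by parts in \cite{GK23}.

\subsection*{Organization of Paper}
Section \ref{s:pre} collects elementary facts about the model. We introduce the flux in Section \ref{s:flux} and derive the differential equation in Section \ref{s:force}. Sections \ref{s:ub} and \ref{s:lb} prove the two halves of Theorem \ref{thm:mom}. Theorem \ref{thm:rate} and Corollary \ref{cor:fluct} are deduced in Section \ref{s:rate}. Section \ref{s:semi} treats the semi-discrete model.

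\section{Preliminaries}\label{s:pre}

\subsection*{Notation}
We write $a:=\sigma_*^2/2$, $b:=\sigma^2/2$ and $\psi_t(p):=\log\bE e^{ph_t}$. When $t$ is fixed, we put
\[
Z_x:=\frac{Z(0,0;t,x)}{q_t(x)}=\sum_{\pi}\wt_x(\pi)\ \ge1,\qquad h(x):=\log Z_x .
\]
Here $\wt_x(\pi)$ is the product of the weights of the chain $\pi$, times the joint density at its points of a Brownian bridge from $(0,0)$ to $(t,x)$. For a set $E$ of chains, $Z_x[E]$ is the sum restricted to $E$. Under the polymer measure $Q_x$ we choose $\pi$ with probability $\wt_x(\pi)/Z_x$ and join its points by independent Brownian bridges to get a path $X$. For fixed $s\in(0,t)$, the density of $X_s$ is
\[
\rho_x(s,z)=\frac{A(z)B_x(z)}{Z_x},\qquad A(z):=Z(0,0;s,z),\quad B_x(z):=\frac{Z(s,z;t,x)}{q_t(x)}.
\]
On these functions a prime denotes $\partial_z$. Adding a point $(s,z,w)$ to $\omega$ multiplies $Z_x$ by $1+w\rho_x(s,z)$.

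\subsection*{Poisson tools}
We use the multivariate Mecke formula and the Harris--FKG inequality for Poisson processes \cite[Theorems 4.4 and 20.4]{LP18}. The first computes the mean of a sum over distinct points by adding these points to $\omega$ and integrating against the intensity. The second says that increasing functions of $\omega$ are nonnegatively correlated.

The law of $\omega$ is invariant under the shear $(s,z,w)\mapsto(s,z-\varphi(s),w)$, for any continuous $\varphi$. Shearing by $\varphi(s)=xs/t$ turns $Z_0$ into $Z_x$. Hence $x\mapsto h(x)$ is stationary, and the law of $X_s-xs/t$ under $\bE Q_x$ does not depend on $x$. Let $G(u,s):=\min(u,s)-us/t$ be the covariance of the bridge. The Cameron--Martin formula gives, chain by chain,
\begin{equation}\label{eq:CM}
Z_x\,Q_x\big[e^{\lambda(X_u-xu/t)}\big]=e^{\lambda^2G(u,u)/2}\,Z_x\big(\omega\text{ sheared by }\lambda G(u,\cdot)\big).
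\end{equation}

Let $\omega^\circ$ be $\omega$ with a time slab of length $\tau$ emptied. By the Mecke formula and the semigroup property, a partition function across the slab satisfies
\begin{equation}\label{eq:anneal}
\bE[Z\mid\omega^\circ]=e^{m\tau}Z(\omega^\circ),\qquad Z\ge Z(\omega^\circ).
\end{equation}
By Jensen's inequality, emptying the slab lowers $\bE h_t$ and $\psi_t(p)$, $p\le1$, by at most $m\tau$. Since $\|q_r'\|_{L^1}\le r^{-1/2}$ is integrable near $r=0$, the same first moment computation shows the following. For fixed $s$, almost surely, the series for $A$ and $B_x$ converge absolutely in $W^{1,1}(\bR)$. In particular $\rho_x(s,\cdot)$ is bounded, has an integrable derivative and vanishes at infinity.

\begin{lemma}\label{lem:second}
We have $\bE Z_0^2\le Ce^{Ct}$. If $\sigma^2\sqrt t\le1$, then $\bE Z_0^2\le e^{2mt}(1+2\sigma^2\sqrt t)$.
\end{lemma}

\begin{proof}
Sort pairs of chains by the number $k$ of common points. The Mecke formula gives
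\[
e^{-2mt}\,\bE Z_0^2=\sum_{k\ge0}\sigma^{2k}\int_{0<s_1<\dots<s_k<t}\frac{\prod_{i=0}^kq_{2(s_{i+1}-s_i)}(0)}{q_{2t}(0)}\,ds=\sum_{k\ge0}\frac{\sqrt\pi}{\Gamma(\frac{k+1}2)}\Big(\frac{\sigma^2\sqrt t}{2}\Big)^k .
\]
Both claims follow, the second because $\sqrt\pi/\Gamma(\frac{k+1}{2})\le2$.
\end{proof}

For $t\ge2$, let $U_t$ be $\log Z(0,0;t,0)$ computed with the slabs $[0,1]$ and $[t-1,t]$ emptied. Empty also $[s-1,s+1]$ and use $q_2(z'-z)\ge q_1(z)q_1(z')$. This gives
\begin{equation}\label{eq:super}
U_{s+t}\ge U_s+\tilde U_t\qquad(s,t\ge2),
\end{equation}
where $\tilde U_t$ is a copy of $U_t$ independent of $U_s$.

\begin{lemma}\label{lem:limits}
The limit $F$ exists. Both $\psi_t(p)/t$ and $t^{-1}\log\bE e^{pU_t}$ converge to $\Lambda(p)$, uniformly on $[0,1]$. Moreover,
\begin{equation}\label{eq:conc}
p\,\bE h_t\le\psi_t(p)\le p\,\bE h_t+e^mp^2\lceil t\rceil\qquad(0\le p\le1),
\end{equation}
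so that $\Lambda(p)/p\to F$ as $p\downarrow0$.
\end{lemma}

\begin{proof}
By \eqref{eq:anneal}, the means and the logarithmic moments of $U_t$ and $h_t$ differ by $O(\log t)$. The limits therefore exist by \eqref{eq:super} and Fekete's lemma. The functions $\psi_t/t$, $t\ge1$, are convex, nondecreasing and uniformly bounded on $[0,2]$, so they are uniformly Lipschitz on $[0,1]$.

Let $\mathcal F_k$ be generated by the points before time $k$. Let $h^{(k)}$ be $h_t$ with the slab $[k-1,k]$ emptied, and put $d_k:=\bE[h_t-h^{(k)}\mid\mathcal F_k]\ge0$. The martingale increments of $h_t$ are $d_k-\bE[d_k\mid\mathcal F_{k-1}]$, and \eqref{eq:anneal} gives $\bE[e^{d_k}\mid\mathcal F_{k-1}]\le e^m$. The upper bound in \eqref{eq:conc} now follows from $e^{pd}\le1+pd+p^2e^d$ for $d\ge0$. The lower bound is Jensen's inequality.
\end{proof}

\section{The Flux Between Two Polymers}\label{s:flux}

Fix $t>0$ and $x>0$. At time $s$, define
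\[
D(z,z'):=B_0(z)B_x(z')-B_0(z')B_x(z),\qquad R:=B_0B_x'-B_0'B_x .
\]

\begin{lemma}\label{lem:tp}
The quantities $D(z,z')$, for $z<z'$, and $R(z)$ are nonnegative and nondecreasing in $\omega$.
\end{lemma}

\begin{proof}
For a finite configuration, let $\Delta_{s,t}(z,z';y,y')$ be the $2\times2$ determinant of the partition functions from $(s,z),(s,z')$ to $(t,y),(t,y')$. For the empty configuration it has the sign of $(z'-z)(y'-y)$. Adding a point $(r,\zeta,w)$ with $s<r<t$ adds the rank one kernel $wZ(s,\cdot\,;r,\zeta)Z(r,\zeta;t,\cdot)$. By the semigroup property at time $r$, the determinant changes by
\[
w\int\Delta_{s,r}(z,z';\zeta,\zeta')\,\Delta_{r,t}(\zeta,\zeta';y,y')\,d\zeta' .
\]
Let $z<z'$ and $y<y'$. By induction on the number of points, both factors have the sign of $\zeta'-\zeta$. This proves the claim for $D$ and finite configurations. The general case follows by taking limits, and $R(z)=\lim_{\delta\downarrow0}D(z,z+\delta)/\delta$ for almost every $z$.
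\end{proof}

We define the \emph{flux} $W$ and two measures of the separation of the polymers by
\begin{align*}
W(s,z)&:=\rho_0\rho_x'-\rho_0'\rho_x=\frac{A^2R}{Z_0Z_x},\\
S(s)&:=\iint\sgn(z'-z)\,\rho_0(s,z)\rho_x(s,z')\,dz\,dz'=\iint_{z<z'}\frac{A(z)A(z')D(z,z')}{Z_0Z_x}\,dz\,dz',\\
Y(s)&:=Q_x[X_s]-Q_0[X_s]=\iint_{z<z'}(z'-z)\frac{A(z)A(z')D(z,z')}{Z_0Z_x}\,dz\,dz'.
\end{align*}
All three are nonnegative. One may think of $W$ as the density of the last point at which two independent polymers meet. We only need the following consequence of this picture.

\begin{lemma}\label{lem:flux}
For fixed $u\in(0,t)$, almost surely,
\[
\int_0^u\!\!\int W\,dz\,ds=S(u)\qquad\text{and}\qquad\int_0^t\!\!\int W\,dz\,ds=1 .
\]
\end{lemma}

\begin{proof}
First let $\omega$ be finite. Between the times of its points, $A(z)A(z')$ solves the forward heat equation in $(z,z')$ and $D$ solves the backward one. On the diagonal $D=0$ and $\partial_{z'}D=-\partial_zD=R$. Green's formula on $\{z<z'\}$ therefore gives
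\[
\frac{d}{ds}\iint_{z<z'}A(z)A(z')D(z,z')\,dz\,dz'=\int A^2R\,dz,
\]
that is, $dS/ds=\int W\,dz$.

Next, $S$ is continuous at the time $r$ of a point. Indeed, $S(s)$ is the mean sign of the difference of two independent polymers. If they do not both pass through the point, the difference is nonzero at time $r$ almost surely. If they do, then given the chains, the difference at a nearby time $s$ is Gaussian with mean $O(|s-r|)$ and variance of order $|s-r|$. Its mean sign tends to zero from both sides. The same argument gives $S(0+)=0$, and $S(t-)=1$ because $x>0$.

For general $\omega$, multiply the identities by $Z_0Z_x$ and apply them to the points with $|z|\le n$. By Lemma \ref{lem:tp} and the convergence in $W^{1,1}$, all integrands increase to their limits as $n\to\infty$. Monotone convergence finishes the proof.
\end{proof}

\section{The Force Identity}\label{s:force}

We now use the invariance of the Poisson intensity under spatial translations. For a point $(s_i,z_i,w_i)$ of $\omega$, let $\partial_iZ_x$ be the termwise derivative of $Z_x$ in $z_i$, and let $\partial_ih(x):=\partial_iZ_x/Z_x$. Fix $\alpha,\beta\in(-1,1)$ with $\alpha_++\beta_+<1$, and put
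\begin{gather*}
\Phi:=Z_0^\alpha Z_x^\beta,\qquad K(s,z):=\int\mu(dw)\int_0^wr\,(1+r\rho_0)^{\alpha-1}(1+r\rho_x)^{\beta-1}dr,\\
\kappa(s):=\bE\Big[\Phi\int KW\,dz\Big].
\end{gather*}
Since $0\le K\le b$, Lemma \ref{lem:flux} gives
\begin{equation}\label{eq:kappa}
\kappa\ge0,\qquad\int_0^t\kappa(s)\,ds\le b\,\bE\Phi .
\end{equation}
This bound does not depend on $t$ or $x$, which is the reason the method works.

\begin{proposition}\label{prop:force}
For $x>0$ and bounded measurable $\varphi$,
\[
\bE\Big[\Phi\sum_i\varphi(s_i)\partial_ih(x)\Big]=\alpha\int_0^t\varphi\kappa\,ds,\qquad
\bE\Big[\Phi\sum_i\varphi(s_i)\partial_ih(0)\Big]=-\beta\int_0^t\varphi\kappa\,ds .
\]
\end{proposition}

\begin{proof}
We first check integrability. Let $V(\pi)$ be the sum of the absolute slopes of the segments of $\pi$, including the two end segments. Then $\sum_i|\partial_ih(x)|\le2Q_x[V]$. For $1<\nu<2$, Jensen's inequality and $Z_x\ge1$ give
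\[
\bE(Q_x[V])^\nu\le\bE\sum_\pi\wt_x(\pi)V(\pi)^\nu .
\]
On the right, chains with $k$ points have total mass $(mt)^k/k!$. Their times are uniform and their positions lie on a Brownian bridge. A segment of duration $\delta$ has a slope with $\nu$th moment $O(1+\delta^{-\nu/2})$, and $\delta$ has density at most $k/t$. So the right side is finite, locally uniformly in $x$. By Lemma \ref{lem:second} and $\alpha_++\beta_+<1$, the variable $\Phi$ has a moment of order greater than two. H\"older's inequality now shows that both sums in the statement are absolutely integrable against $\Phi$.

By the Mecke formula, the first expectation equals $\int\varphi(s)\,\bE[\Phi\int I_s(w)\mu(dw)]\,ds$, where
\[
I_s(r):=\int(1+r\rho_0)^\alpha(1+r\rho_x)^{\beta-1}\,r\rho_x'\,dz .
\]
Write $I_s=\int P\,\partial_zH\,dz$ with $P=(1+r\rho_0)^\alpha$ and $H=\int_0^{r\rho_x}(1+y)^{\beta-1}dy$. Differentiating in $r$ and integrating by parts in $z$, we get
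\[
\frac{dI_s}{dr}=\int(\partial_rP\,\partial_zH-\partial_zP\,\partial_rH)\,dz=\alpha\int r\,(1+r\rho_0)^{\alpha-1}(1+r\rho_x)^{\beta-1}\,W\,dz .
\]
Since $I_s(0)=0$, the first identity follows. Exchanging the two polymers reverses the sign of $W$ and gives the second.
\end{proof}

To apply the proposition, we differentiate the shear identities of Section \ref{s:pre} chain by chain:
\begin{equation}\label{eq:gen}
\partial_xh(x)=-\sum_i\frac{s_i}{t}\,\partial_ih(x),\qquad Q_x[X_u]-\frac{xu}{t}=-\sum_iG(u,s_i)\,\partial_ih(x).
\end{equation}
The integrability shown above makes $h(x)$, and the expectations below, locally absolutely continuous in $x$.

\begin{corollary}\label{cor:ode}
Let $\alpha=\beta=\theta\in(0,\frac12)$ and $M(x):=\bE[Z_0^\theta Z_x^\theta]$. For $u\in(0,t)$ and almost every $x>0$,
\begin{equation}\label{eq:ode}
M'(x)=\frac{\theta x}{2t}M(x)-\theta^2\int_0^t\min\Big(1,\frac su\Big)\kappa(s)\,ds-\frac{\theta}{2u}\,\bE[\Phi\,Y(u)].
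\end{equation}
\end{corollary}

\begin{proof}
By \eqref{eq:gen} and Proposition \ref{prop:force},
\[
M'(x)=-\theta^2\int_0^t\frac st\,\kappa\,ds,\qquad\bE[\Phi\,Y(u)]=\frac{xu}{t}M(x)-2\theta\int_0^tG(u,s)\,\kappa\,ds .
\]
Combine these using $s/t=\min(1,s/u)-G(u,s)/u$.
\end{proof}

\begin{corollary}\label{cor:incr}
For $x\in\bR$, $0\le p<1$ and $|\lambda|\le1$,
\begin{equation}\label{eq:incr}
\bE\big[Z_0^p\,(h(0)-h(x))\big]\le bp|x|\,\bE Z_0^p,\qquad\bE e^{\lambda(h(x)-h(0))}\le e^{b\lambda^2|x|}.
\end{equation}
\end{corollary}

\begin{proof}
By reflection we may take $x>0$. We have
\begin{equation}\label{eq:slope}
\bE[\Phi\,\partial_xh(x)]=-\alpha\int_0^t\frac st\,\kappa(s)\,ds .
\end{equation}
Apply \eqref{eq:kappa} with $(\alpha,\beta)=(p,0)$ and with $(\alpha,\beta)=(-\lambda,\lambda)$, and integrate in $x$. Fatou's lemma covers $|\lambda|=1$.
\end{proof}

Everything in this section remains valid when a fixed time slab is emptied, provided that $\kappa$ is set to zero on that slab.

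\section{Proof of Upper Bound}\label{s:ub}

We need to control the last term of \eqref{eq:ode}. It comes only from disjoint pairs of chains, and for those we have an inequality of van den Berg--Kesten type.

\begin{lemma}\label{lem:bk}
Let $0<\theta<1$ and let $E$ be a deterministic measurable set of chains. If $(\pi_0,\pi_x)$ is sampled from $Q_0\otimes Q_x$, then
\[
\bE\Big[Z_0^\theta Z_x^\theta\ Q_0\otimes Q_x\big(\pi_0\cap\pi_x=\emptyset,\ \pi_x\in E\big)\Big]\le\bE Z_0^\theta\cdot\bE\big(Z_x[E]\big)^\theta .
\]
The same holds with $0$ and $x$ exchanged, and with a slab emptied.
\end{lemma}

\begin{proof}
Since $Z_x(\omega)\ge Z_x[E](\omega\setminus\pi_0)$, the left side is at most
\[
\bE\sum_{\pi_0}\wt_0(\pi_0)\,Z_0(\omega)^{\theta-1}\big(Z_x[E](\omega\setminus\pi_0)\big)^\theta
=\int\wt_0(\pi)\,\bE\Big[Z_0(\omega\cup\pi)^{\theta-1}\big(Z_x[E](\omega)\big)^\theta\Big]d\pi .
\]
Here $d\pi$ is the intensity measure on chains and we used the Mecke formula. The first factor in the expectation is decreasing in $\omega$ and the second is increasing. By Harris' inequality, the expectation is at most the product of their means. Finally, the Mecke formula again gives $\int\wt_0(\pi)\,\bE Z_0(\omega\cup\pi)^{\theta-1}d\pi=\bE Z_0^\theta$.
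\end{proof}

\begin{proposition}\label{prop:ub}
For $0<\theta<\frac12$ we have $\Lambda(2\theta)\le2\Lambda(\theta)+b^2\theta^3$.
\end{proposition}

\begin{proof}
Let $t\ge2$. In this proof we empty the slab $[0,1]$, which does not change $\Lambda$, and constants may depend on $\theta$. Put $N:=\bE Z_0^\theta=\bE Z_x^\theta\ge1$.

Let $v(\pi)$ be the slope of the first segment of $\pi$. As there are no points before time $1$,
\[
Y(1)=Q_0\otimes Q_x\big[v(\pi_x)-v(\pi_0)\big].
\]
If the chains have a common point, exchange their parts before the last such point. This involution preserves the product of the weights and exchanges the initial slopes. Such pairs therefore contribute zero. For the remaining pairs we bound the difference by $|v(\pi_x)|+|v(\pi_0)|$ and apply Lemma \ref{lem:bk}:
\[
\bE[\Phi\,Y(1)]\le N\int_0^\infty\Big(\bE\big(Z_x[\,|v|>y]\big)^\theta+\bE\big(Z_0[\,|v|>y]\big)^\theta\Big)dy .
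\]
Each expectation in the integrand is at most $N$. The first segment has duration at least one, so also $\bE Z_x[\,|v-x/t|>y]\le2e^{mt-y^2/2}$. We use this bound and Jensen's inequality for $y\ge2\sqrt{mt}$, and obtain
\[
\bE[\Phi\,Y(1)]\le N^2\big(x/t+C\sqrt t\big).
\]

Insert this and \eqref{eq:kappa} into \eqref{eq:ode} with $u=1$:
\[
M'(x)\ge\Big(\frac{\theta x}{2t}-\theta^2b\Big)M(x)-N^2\big(x/t+C\sqrt t\big).
\]
The integrating factor is
\[
\exp\Big(\theta^2bx-\frac{\theta x^2}{4t}\Big)=\exp\Big(b^2\theta^3t-\frac{\theta(x-2\theta bt)^2}{4t}\Big).
\]
It vanishes at infinity, and $M(x)\le M(0)$ by Cauchy--Schwarz. Integrating over $(0,\infty)$ gives
\[
\bE Z_0^{2\theta}=M(0)\le Ct\,N^2e^{b^2\theta^3t}.
\]
Take logarithms, divide by $t$ and let $t\to\infty$.
\end{proof}

\subsection*{Proof of the upper bound in Theorem \ref{thm:mom}}
By continuity we may assume $0<p<1$. Proposition \ref{prop:ub} says that
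\[
\frac{\Lambda(p)}{p}-\frac{\Lambda(p/2)}{p/2}\le\frac{b^2p^2}{8}.
\]
Summing over $p,p/2,p/4,\dots$ and using Lemma \ref{lem:limits}, we get
\begin{equation}\label{eq:Lub}
\Lambda(p)\le pF+\frac{b^2p^3}{6}=pF+\frac{\sigma^4p^3}{24}.
\end{equation}

To return to finite times, split the polymer at time $s$:
\begin{equation}\label{eq:split}
e^{h_{s+t}}=\int q_{st/(s+t)}(y)\,e^{h^1(y)+h^2(y)}\,dy .
\end{equation}
By time reversal, $h^1$ and $h^2$ are independent copies of the process $h(\cdot)$ with horizons $s$ and $t$. Write $\langle\cdot\rangle$ for the average over $y$ against the Gaussian density. Then $h_{s+t}\ge\langle h^1\rangle+\langle h^2\rangle$. Jensen's inequality under the measure tilted by $e^{ph^1(0)}$, together with \eqref{eq:incr}, gives
\[
\log\bE e^{p\langle h^1\rangle}\ge\psi_s(p)-bp^2\langle|y|\rangle,
\]
and likewise for $h^2$. Hence
\[
\psi_{s+t}(p)\ge\psi_s(p)+\psi_t(p)-\sigma^2p^2\sqrt{\min(s,t)} .
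\]
Since $\sqrt s+\sqrt t-\sqrt{s+t}\ge\frac12\sqrt{\min(s,t)}$, the function $t\mapsto\psi_t(p)-2\sigma^2p^2\sqrt t$ is superadditive. It is therefore at most $t\Lambda(p)$, and \eqref{eq:Lub} completes the proof. \qed

\section{Proof of Lower Bound}\label{s:lb}

The kernel $K$ is small where the polymer densities are large. We show that a definite share of the flux lies where they are not, by comparing with an environment in which a short slab is empty. Let $\tau$ be a maximizer in \eqref{eq:sigmastar}, and put $\gamma:=e^{-8m\tau}/(1+2\sigma^2\sqrt\tau)$. In this section $\alpha=\beta=\theta\in(0,\frac12)$.

\begin{lemma}\label{lem:slab}
For $x>0$ and $\tau\le s\le t-\tau$,
\[
\kappa(s)\ge a\,\bE\Big[\Phi\int W\,dz\Big],\qquad\bE[\Phi\,Y(s)]\ge\frac{\gamma\sqrt\tau}{2}\,\bE[\Phi\,S(s)].
\]
\end{lemma}

\begin{proof}
A superscript $\circ$ marks quantities computed with the slab $(s-\tau,s+\tau)$ emptied, and $\bE^\circ$ is the expectation given $\omega^\circ$. The densities $\rho_0^\circ$ and $\rho_x^\circ$ are mixtures of Gaussians of variance $\tau/2$, so they are at most $\tau^{-1/2}$. In particular $\gamma K^\circ\ge a$.

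We start with two lower bounds. We have
\[
\Phi KW=A^2R\int\mu(dw)\int_0^wr\,\big[(Z_0+rAB_0)(Z_x+rAB_x)\big]^{\theta-1}dr .
\]
By Lemma \ref{lem:tp}, $A^2R\ge(A^\circ)^2R^\circ$. The function $(y,y')\mapsto(yy')^{\theta-1}$ is convex. By \eqref{eq:anneal}, the conditional mean of each of the two factors in the bracket is $e^{2m\tau}$ times its value at $\omega^\circ$. Jensen's inequality, and the same argument for $Y$, give
\begin{equation}\label{eq:slab1}
\bE^\circ[\Phi KW]\ge e^{-4m\tau}\Phi^\circ K^\circ W^\circ,\qquad\bE^\circ[\Phi Y]\ge e^{-4m\tau}\Phi^\circ Y^\circ .
\end{equation}

For the upper bounds we use $(Z_0Z_x)^{\theta-1}\le(Z_0^\circ Z_x^\circ)^{\theta-1}$ and the conditional independence of $A$ and $D$. Lemma \ref{lem:second} and Cauchy--Schwarz give
\[
\bE^\circ[A(z)A(z')]\le e^{2m\tau}(1+2\sigma^2\sqrt\tau)\,A^\circ(z)A^\circ(z').
\]
In the expansion of $D$, pairs of chains with a common point in the slab cancel, by exchanging their parts before the first such point. The Mecke formula for the remaining pairs gives $\bE^\circ D=e^{2m\tau}D^\circ$. By Fatou's lemma, $\bE^\circ R\le e^{2m\tau}R^\circ$. Thus
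\begin{equation}\label{eq:slab2}
\bE^\circ[\Phi W]\le\gamma^{-1}e^{-4m\tau}\,\Phi^\circ W^\circ,\qquad\bE^\circ[\Phi S]\le\gamma^{-1}e^{-4m\tau}\,\Phi^\circ S^\circ .
\end{equation}

The first claim follows from \eqref{eq:slab1}, \eqref{eq:slab2} and $\gamma K^\circ\ge a$. For the second, let $P_0$ and $P_x$ be the distribution functions of $\rho_0^\circ$ and $\rho_x^\circ$. Lemma \ref{lem:tp} implies $P_0\ge P_x$, and so
\[
S^\circ=2\int\rho_x^\circ\,(P_0-P_x)\,dz\le2\tau^{-1/2}\int(P_0-P_x)\,dz=2\tau^{-1/2}\,Y^\circ .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lb}
For $t\ge4\tau$ and $0<\theta<\frac12$,
\[
\psi_t(2\theta)\ge2\psi_t(\theta)+a^2\theta^3t-C\theta^2\sqrt t .
\]
\end{proposition}

\begin{proof}
Use \eqref{eq:ode} with $u=\tau$. By Lemmas \ref{lem:slab} and \ref{lem:flux},
\[
\int_\tau^{t-\tau}\kappa\,ds\ge a\,\bE\big[\Phi\,(S(t-\tau)-S(\tau))\big].
\]
Since $\theta a\le\gamma\sigma^2/4\le\gamma/(4\sqrt\tau)$, Lemma \ref{lem:slab} also gives $\frac{\theta}{2\tau}\bE[\Phi Y(\tau)]\ge\theta^2a\,\bE[\Phi S(\tau)]$. Therefore
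\[
M'(x)\le\frac{\theta x}{2t}M(x)-\theta^2a\,\bE[\Phi\,S(t-\tau)].
\]

For large $x$ the polymers are already ordered at time $t-\tau$. Indeed,
\[
1-S(t-\tau)\le2Q_0(X_{t-\tau}>x/2)+2Q_x(X_{t-\tau}<x/2).
\]
Under the corresponding Brownian bridges, each of these two events has probability at most $e^{-x^2/32\tau}$. For any event $E$ of paths we have $\Phi\,Q_0(E)\le Z_x^{1/2}(Z_0Q_0(E))^{1/2}$, and $\bE[Z_0Q_0(E)]$ is $e^{mt}$ times the bridge probability of $E$. The same holds for $Q_x$. By Cauchy--Schwarz,
\[
\bE\big[\Phi\,(1-S(t-\tau))\big]\le4e^{mt-x^2/64\tau}.
\]
As $M\ge1$ and $S\ge0$, we conclude that
\[
(\log M)'(x)\le\frac{\theta x}{2t}-\theta^2a+\theta^2a\min\big(1,4e^{mt-x^2/64\tau}\big).
\]
Integrating from $0$ to $2\theta at$ gives
\[
\log M(2\theta at)\le\psi_t(2\theta)-a^2\theta^3t+C\theta^2\sqrt t .
\]
By Harris' inequality, the left side is at least $2\psi_t(\theta)$.
\end{proof}

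It remains to compare the mean of $h_t$ with $Ft$.

\begin{lemma}\label{lem:mean}
For $t\ge1$ we have $Ft-Ct^{1/3}\le\bE h_t\le Ft$.
\end{lemma}

\begin{proof}
The second inequality follows from the upper bound in Theorem \ref{thm:mom} as $p\downarrow0$. For the first, it suffices to prove $\bE h_{2t}\le2\bE h_t+Ct^{1/3}$ and to sum over $t,2t,4t,\dots$.

Take $s=t$ in \eqref{eq:split} and let $H(y):=h^1(y)+h^2(y)-h^1(0)-h^2(0)$. We must bound $\bE\log\int q_{t/2}\,e^{H}$. The process $H$ has stationary increments, and \eqref{eq:incr} gives $\|H(y)\|_4\le C\sqrt{|y|}$ for $|y|\ge1$. Put
\[
L(k):=\log_+\Big(\frac1k\int_0^ke^{H(y)}dy\Big).
\]
Then $\|L(1)\|_4\le C$, again by \eqref{eq:incr}. Also $L(2k)\le\max(L(k),\tilde L(k))+|H(k)|$, where $\tilde L(k)$ has the law of $L(k)$. Hence $\|L(2k)\|_4\le2^{1/4}\|L(k)\|_4+C\sqrt k$, and so $\|L(k)\|_4\le C\sqrt k$ when $k$ is a power of two.

Choose such a $k$ in $[t^{2/3},2t^{2/3})$, and let $\Xi_j$ be the logarithm of the average of $e^H$ over $[jk,(j+1)k]$. Then $\|(\Xi_j)_+\|_4\le C(1+|j|)^{1/2}t^{1/3}$. On this interval $y^2/t\ge(|j|-1)_+^2t^{1/3}$, so
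\[
\log\int q_{t/2}\,e^H\le C\log(2t)+\sum_{j\in\mathbb Z}\Big(\Xi_j-\tfrac12(|j|-1)_+^2\,t^{1/3}\Big)_+ .
\]
For $|j|\ge2$ we use $(\Xi-r)_+\le\Xi_+^4/r^3$. The mean of the right side is then at most $Ct^{1/3}$.
\end{proof}

\subsection*{Proof of the lower bound in Theorem \ref{thm:mom}}
Let $t\ge4\tau$ and $0<p<1$. Proposition \ref{prop:lb} gives
\[
\frac{\psi_t(p)}{p}-\frac{\psi_t(p/2)}{p/2}\ge\frac{a^2p^2t}{8}-Cp\sqrt t .
\]
Summing dyadically, we get $\psi_t(p)\ge p\,\bE h_t+a^2p^3t/6-Cp^2\sqrt t$. This extends to $p=1$ by continuity, and to $1\le t<4\tau$ by \eqref{eq:conc} after increasing $C$. Since $a^2/6=\sigma_*^4/24$, Lemma \ref{lem:mean} completes the proof. \qed

\section{The Rate Function and Fluctuations}\label{s:rate}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The bounds on $m-F$ are the case $p=1$ of Theorem \ref{thm:mom}. We claim that for $0<\epsilon<m-F$ the limit \eqref{eq:J} exists and
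\begin{equation}\label{eq:legendre}
J(\epsilon)=\sup_{0\le p\le1}\big(p(F+\epsilon)-\Lambda(p)\big).
\end{equation}
Markov's inequality gives the required upper bound on the probability. For the lower bound, fix $y\in(F+\epsilon,m)$ and a large $t$. Write $T=kt+r$ with $2\le r<t+2$. By \eqref{eq:super}, $h_T$ is at least $\log q_r(0)$ plus a sum of $k$ independent copies of $U_t$. Cram\'er's theorem \cite[Section 2.2]{DZ98} gives
\[
\liminf_{T\to\infty}\frac1T\log\bP\big(h_T\ge(F+\epsilon)T\big)\ge-\sup_{p\ge0}\Big(py-\frac1t\log\bE e^{pU_t}\Big).
\]
For $p\ge1$ and large $t$ we have $\log\bE e^{pU_t}\ge p\log\bE e^{U_t}>pyt$, so the supremum may be restricted to $[0,1]$. Let $t\to\infty$, using Lemma \ref{lem:limits}, and then let $y\downarrow F+\epsilon$. This proves \eqref{eq:legendre}.

Finally, $\sup_{p\ge0}(p\epsilon-\sigma^4p^3/24)=\frac{4\sqrt2}{3}\sigma^{-2}\epsilon^{3/2}$. The maximizer $\sqrt{8\epsilon}/\sigma^2$ is less than one because $\epsilon<\sigma^4/24$. This gives the lower bound on $J$. The same formula with $\sigma_*$ gives the upper bound.
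\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fluct}]
The upper bound on the tail is Markov's inequality with $p=\sqrt{8y}\,\sigma^{-2}t^{-1/3}$. For the lower bound, write $\phi(p):=\log\bE e^{p(h_t-Ft)}$. By Theorem \ref{thm:mom}, $cp^3t\le\phi(p)\le Cp^3t$ for $Ct^{-1/3}\le p\le1$. For such $p\le\frac12$, the Paley--Zygmund inequality gives
\[
\bP\big(p(h_t-Ft)\ge\phi(p)-\log2\big)\ge\tfrac14e^{2\phi(p)-\phi(2p)}\ge e^{-Cp^3t}.
\]
Take $p$ to be a large multiple of $\sqrt y\,t^{-1/3}$. Since $\bE h_t\le Ft$, this also gives $\Var h_t\ge ct^{2/3}$.

Next we bound the variance by the displacement $d(s):=\bE Q_0|X_s|$. Integrate \eqref{eq:slope} in $x$ with $\beta=0$, use $K\le b$, divide by $\alpha$ and let $\alpha\downarrow0$. With Lemma \ref{lem:flux}, this yields
\[
\Var h(0)-\operatorname{Cov}\big(h(0),h(x_0)\big)\le\frac bt\int_0^{x_0}\!\!\int_0^t\bE[1-S(s)]\,ds\,dx .
\]
The covariance tends to zero as $x_0\to\infty$. Indeed, $h(0)$ can be approximated in $L^2$ by functions of the points in a compact subset of $(0,t]\times\bR$, and a large shear moves such a set off itself. By shear invariance,
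\[
\bE[1-S(s)]\le2\,\bE Q_0\Big(X_s>\frac{xs}{2t}\Big)+2\,\bE Q_x\Big(X_s<\frac{xs}{2t}\Big)=2\,\bE Q_0\Big(|X_s|>\frac{xs}{2t}\Big).
\]
Hence
\begin{equation}\label{eq:var}
\delta^2:=\Var h_t\le4b\int_0^t\frac{d(s)}{s}\,ds .
\end{equation}

Conversely, let $\chi(\lambda):=\log Q_0[e^{\lambda X_s}]$. By \eqref{eq:CM}, $\chi(\lambda)-\lambda^2G(s,s)/2$ is a difference of two variables with the law of $h_t$. By convexity, $\lambda|Q_0[X_s]|\le\max(\chi(\lambda),\chi(-\lambda))$ for $\lambda>0$. Thus
\[
\bE\big|Q_0[X_s]\big|\le\inf_{\lambda>0}\Big(\frac{\lambda s}{2}+\frac{4\delta}{\lambda}\Big)\le3\sqrt{s\delta}.
\]
Fatou's lemma applied to $(\chi(\lambda)+\chi(-\lambda))/\lambda^2$ gives $\bE\Var_{Q_0}X_s\le s$. So $d(s)\le\sqrt s\,(1+3\sqrt\delta)$, and \eqref{eq:var} becomes $\delta^2\le8b\sqrt t\,(1+3\sqrt\delta)$. It follows that $\delta\le Ct^{1/3}$ and $d(s)\le C\sqrt s\,t^{1/6}$.

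Lastly, the times $s\le\eta t$ contribute at most $C\sqrt\eta\,t^{2/3}$ to \eqref{eq:var}. Taking $\eta$ small and using $\delta^2\ge ct^{2/3}$, we get $\sup_sd(s)\ge ct^{2/3}$.
\end{proof}

\section{Semi-discrete Polymer Models}\label{s:semi}

We now prove Theorem \ref{thm:semi}. Translation in time replaces the shear. The polymer densities become probabilities, which are at most one, so no slab comparison is needed.

\subsection{Moment exponents}
For $p>0$ let
\[
g_p(\xi):=\lim_{n\to\infty}\frac1{pn}\log\bE Z_n(n\xi)^p,\qquad f_p(\lambda):=\sup_{\xi>0}\big(g_p(\xi)-\lambda\xi\big).
\]
The function $Z_n(T)$ is nondecreasing in $T$. Restricting the $n$th jump to $[T,T+1]$ gives
\begin{equation}\label{eq:super2}
Z_{n+n'}(T+T'+1)\ge Z_n(T)\,\tilde Z_{n'}(T'),
\end{equation}
with an independent copy on the right. By superadditivity, $g$ and $g_p$ exist and are concave, hence continuous, on $(0,\infty)$. Jensen's inequality gives $g_p(\xi)\le1+\log\xi+C_p\xi$, so $g_p(0+)=-\infty$. The proof of \eqref{eq:conc} applies to unit time slabs without change and gives $g\le g_p\le g+e^mp\xi$ for $p\le1$. Thus
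\begin{equation}\label{eq:fsmall}
f(\lambda)\le f_p(\lambda)\le f(\lambda-e^mp)\qquad(0<p\le1).
\end{equation}

\subsection{The flux}
Fix $n\ge2$ and $0<x<T$, and let $Z_\pm:=Z_n(T\pm x)$. Let $A_i(s)$ be the partition function from the origin to line $i$ at time $s$, and $B_i^\pm(s)$ the one from there to line $n$ at time $T\pm x$. The probability of being on line $i$, and the rate of jumps from it, are
\[
\rho_i^\pm=A_iB_i^\pm/Z_\pm,\qquad j_i^\pm=A_iB_{i+1}^\pm/Z_\pm,\qquad j_0^\pm=j_n^\pm=0 .
\]
Before the end time $T\pm x$, the function $\rho_i^\pm$ is continuous with derivative $j_{i-1}^\pm-j_i^\pm$. We set it to zero afterwards. For $s<T-x$ we have $\rho_i^-j_{i-1}^+=\rho_i^+j_{i-1}^-$, and therefore
\[
W_i:=\rho_i^-\,\partial_s\rho_i^+-\rho_i^+\,\partial_s\rho_i^-=\rho_i^+j_i^--\rho_i^-j_i^+=\frac{A_i^2\,(B_i^+B_{i+1}^--B_i^-B_{i+1}^+)}{Z_-Z_+}
\]
for $i<n$, while $W_n=0$. By exchanging paths at their first meeting, the bracket is the total weight of pairs of paths that never meet, one from line $i+1$ ending at $T-x$ and one from line $i$ ending at $T+x$. In particular $W_i\ge0$.

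Consider the curve $s\mapsto(\rho_i^-(s),\rho_i^+(s))$ in $[0,1]^2$. Fill its jumps, which occur only for $i=n$, with straight segments. For $i=1$ the curve starts at $(1,1)$, and we close it along the diagonal. The resulting loop passes through the origin and turns counterclockwise around it, so it bounds a star-shaped region $\Omega_i$.

\begin{lemma}\label{lem:area}
The areas satisfy $\sum_i|\Omega_i|=\frac12$.
\end{lemma}

\begin{proof}
Let $S:=\sum_{i,k}\sgn(i-k)\,\rho_i^-\rho_k^+$. For $s<T-x$,
\[
\partial_sS=\sum_{i<n}\Big(j_i^-(\rho_i^++\rho_{i+1}^+)-j_i^+(\rho_i^-+\rho_{i+1}^-)\Big)=\sum_iW_i .
\]
We have $S(0)=0$, and $S\to1-\rho_n^+(T-x)$ as $s\uparrow T-x$. The jump of $\rho_n^-$ at $T-x$ adds $\rho_n^+(T-x)$ to $\sum_i\oint(\rho_i^-d\rho_i^+-\rho_i^+d\rho_i^-)$. The rest of each loop lies on an axis or on the diagonal and adds nothing. So this sum, which is twice the total area, equals one.
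\end{proof}

\subsection{Doubling the moment}

\begin{proposition}\label{prop:semi}
For all $\lambda$,
\begin{align*}
2f_{2\theta}(\lambda)&\ge f_\theta(\lambda-\theta\sigma_-^2/2)+f_\theta(\lambda+\theta\sigma_-^2/2)&&(\theta>0),\\
2f_{2\theta}(\lambda)&\le f_\theta(\lambda-\theta\sigma^2/2)+f_\theta(\lambda+\theta\sigma^2/2)&&(0<\theta\le1).
\end{align*}
\end{proposition}

\begin{proof}
Let $\Phi:=(Z_-Z_+)^\theta$, $M(x):=\bE\Phi$, $N(T):=\bE Z_n(T)^\theta$ and $P_i^\pm:=(1+w\rho_i^\pm)^\theta$. We claim that
\begin{equation}\label{eq:ode2}
M'(x)=-\bE\Big[\Phi\int\mu(dw)\sum_i\oint\big(P_i^-dP_i^+-P_i^+dP_i^-\big)\Big]-\theta\,\bE[\Phi\,W_1(0)].
\end{equation}
All quantities here are integrable, since the weights are bounded and the number of relevant points is Poisson. Translating both endpoints and all points together leaves $Z_\pm$ unchanged. Between jumps, the derivative of $\log Z_\pm$ in its end time is therefore $j_1^\pm(0)-\sum_k\partial_k\log Z_\pm$, where $\partial_k$ moves the $k$th point in time. The terms $j_1^\pm(0)$ give the last term of \eqref{eq:ode2}. By the Mecke formula, the sums over points give the absolutely continuous parts of the loop integrals. The function $\Phi$ also jumps when $T+x$ or $T-x$ crosses a point of line $n$. By the Mecke formula, these jumps contribute
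\[
\bE\Big[\Phi\int\mu(dw)\,\big((1+w)^\theta-1\big)\big(1-P_n^+(T-x)\big)\Big],
\]
which is the contribution to \eqref{eq:ode2} of the two filled jumps. The diagonal segment contributes zero. This proves the claim.

By Green's theorem, the $i$th loop integral equals
\[
2\theta^2w^2\iint_{\Omega_i}(1+wu)^{\theta-1}(1+wv)^{\theta-1}\,du\,dv .
\]
By Lemma \ref{lem:area}, the first expectation in \eqref{eq:ode2} is at least $\theta^2\sigma_-^2M$, and at most $\theta^2\sigma^2M$ if $\theta\le1$. Since $W_1\ge0$, Harris' inequality gives
\begin{equation}\label{eq:semilb}
M(0)\ge e^{\theta^2\sigma_-^2x}M(x)\ge e^{\theta^2\sigma_-^2x}\,N(T-x)N(T+x).
\end{equation}

Now let $\theta\le1$. For a path $\pi$ from line $2$ at time $0$ to line $n$ at time $T-x$, let $\wt(\pi)$ be its weight and $Z_+^\pi$ the part of $Z_+$ from paths that avoid $\pi$. Then
\[
\Phi\,W_1(0)\le\int\wt(\pi)\,Z_-^{\theta-1}\,(Z_+^\pi)^\theta\,d\pi .
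\]
Condition on the points lying on $\pi$, which $Z_+^\pi$ does not see, and apply Harris' inequality to the others. We get
\[
\theta\,\bE[\Phi\,W_1(0)]\le\theta\,\bE\big[Z_-^{\theta-1}B_2^-(0)\big]\,N(T+x)\le N'(T-x)\,N(T+x).
\]
The last step holds because starting earlier increases $Z_-$ at rate $B_2^-(0)$, in addition to positive jumps. Insert this in \eqref{eq:ode2}, integrate, and use $M(T-)=0$:
\begin{equation}\label{eq:semiub}
\begin{aligned}
M(0)&\le\int_0^Te^{\theta^2\sigma^2x}N'(T-x)N(T+x)\,dx\\
&\le\sum_{0\le k<T}e^{\theta^2\sigma^2(k+1)}N(T-k)N(T+k+1).
\end{aligned}
\end{equation}

Take $T=n\xi$ and let $n\to\infty$. As $N$ is monotone and $g_\theta$ is continuous with $g_\theta(0+)=-\infty$, the bound \eqref{eq:semiub} gives
\[
2g_{2\theta}(\xi)\le\sup_{\xi_1+\xi_2=2\xi}\Big(g_\theta(\xi_1)+g_\theta(\xi_2)+\frac{\theta\sigma^2}{2}|\xi_1-\xi_2|\Big).
\]
Likewise \eqref{eq:semilb} gives the reverse inequality with $\sigma_-$ in place of $\sigma$. By symmetry the absolute value may be dropped. Subtracting $2\lambda\xi$ and maximizing over $\xi$ proves the proposition.
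\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
Apply Proposition \ref{prop:semi} with $\theta=p/2,\dots,p/2^k$. This compares $f_p(\lambda)$ with the average of $f_{p/2^k}$ over the midpoints of $2^k$ equal pieces of an interval centered at $\lambda$. Let $k\to\infty$ and use \eqref{eq:fsmall}. We obtain
\begin{equation}\label{eq:JV}
\frac1{\sigma_-^2}\int_{\lambda-p\sigma_-^2/2}^{\lambda+p\sigma_-^2/2}f(u)\,du\ \le\ p\,f_p(\lambda)\ \le\ \frac1{\sigma^2}\int_{\lambda-p\sigma^2/2}^{\lambda+p\sigma^2/2}f(u)\,du .
\end{equation}
The first inequality holds for all $p>0$ and all $\lambda$, by Fatou's lemma. The second holds for $p\le2$ whenever $f$ is finite on a neighborhood of the interval.

By concavity, $g_p(\xi)=\inf_\lambda(\lambda\xi+f_p(\lambda))$. The function $u\xi+f(u)$ tends to infinity as $|u|\to\infty$, so the first inequality in \eqref{eq:JV} shows that $g_p(\xi)\to\infty$ as $p\to\infty$. Choose $p_0$ with $g_{p_0}(\xi)>y$. The proof of \eqref{eq:legendre} now applies, with the blocks $\log Z_n(n\xi-1)$ from \eqref{eq:super2} and with $[0,p_0]$ in place of $[0,1]$. It shows that $J(\xi,y)$ exists and that
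\[
J(\xi,y)=\sup_{p>0}p\,\big(y-g_p(\xi)\big)=\sup_{p>0,\ \lambda}p\,\big(y-\lambda\xi-f_p(\lambda)\big).
\]
By \eqref{eq:JV},
\[
\frac1{\sigma^2}\sup_{|I|\le2\sigma^2}\int_I\big(y-u\xi-f(u)\big)du\ \le\ J(\xi,y)\ \le\ \frac{\cA(\xi,y)}{\sigma_-^2},
\]
where $I$ runs over compact intervals in the interior of $\{u:f(u)<y-u\xi\}$. If $\ell\le2\sigma^2$, the supremum equals $\cA$. Otherwise, since the integrand is concave, the interval of length $2\sigma^2$ on which it is largest carries at least a fraction $2\sigma^2/\ell$ of $\cA$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aga25} P.~Agarwal. Large deviation principle for last passage percolation models. arXiv:2504.17172, 2025.

\bibitem{BCK14} Y.~Bakhtin, E.~Cator, and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.

\bibitem{BKS12} M.~Bal\'azs, J.~Komj\'athy, and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48, 2012.

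\bibitem{BQS11} M.~Bal\'azs, J.~Quastel, and T.~Sepp\"al\"ainen. Fluctuation exponent of the KPZ/stochastic Burgers equation. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem{BSS26} R.~Basu, V.~Sidoravicius, and A.~Sly. Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier. arXiv:2604.01214, 2026.

\bibitem{BCL23} Q.~Berger, C.~Chong, and H.~Lacoin. The stochastic heat equation with multiplicative L\'evy noise: existence, moments, and intermittency. \emph{Comm. Math. Phys.} 402, 2023.

\bibitem{BL22} Q.~Berger and H.~Lacoin. The continuum directed polymer in L\'evy noise. \emph{J. \'Ec. polytech. Math.} 9, 2022.

\bibitem{Bir04} M.~Birkner. A condition for weak disorder for directed polymers in random environment. \emph{Electron. Commun. Probab.} 9, 2004.

\bibitem{DDV24} S.~Das, D.~Dauvergne, and B.~Vir\'ag. Upper tail large deviations of the directed landscape. arXiv:2405.14924, 2024.

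\bibitem{DT21} S.~Das and L.-C.~Tsai. Fractional moments of the stochastic heat equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem{DZ98} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Springer, second edition, 1998.

\bibitem{GHZ25} S.~Ganguly, M.~Hegde, and L.~Zhang. van den Berg--Kesten-type correlation inequalities for disjoint polymers in the KPZ universality class. arXiv:2512.17823, 2025.

\bibitem{GS13} N.~Georgiou and T.~Sepp\"al\"ainen. Large deviation rate functions for the partition function in a log-gamma distributed random potential. \emph{Ann. Probab.} 41, 2013.

\bibitem{GK23} Y.~Gu and T.~Komorowski. Another look at the Bal\'azs--Quastel--Sepp\"al\"ainen theorem. \emph{Trans. Amer. Math. Soc.} 376, 2023.

\bibitem{Jan15} C.~Janjigian. Large deviations of the free energy in the O'Connell--Yor polymer. \emph{J. Stat. Phys.} 160, 2015.

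\bibitem{JRS26} C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433, 2026.

\bibitem{Jen00} L.~Jensen. \emph{Large deviations of the asymmetric simple exclusion process in one dimension}. PhD thesis, New York University, 2000.

\bibitem{Joh00} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209, 2000.

\bibitem{Kar87} M.~Kardar. Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities. \emph{Nuclear Phys. B} 290, 1987.

\bibitem{KM59} S.~Karlin and J.~McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9, 1959.

\bibitem{LNS23} B.~Landon, C.~Noack, and P.~Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. arXiv:2011.12812.

\bibitem{LS23} B.~Landon and P.~Sosoe. Upper tail bounds for stationary KPZ models. arXiv:2208.01507.

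\bibitem{LP18} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{QT21} J.~Quastel and L.-C.~Tsai. Hydrodynamic large deviations of TASEP. arXiv:2104.04444.

\bibitem{Sep98} T.~Sepp\"al\"ainen. Large deviations for increasing sequences on the plane. \emph{Probab. Theory Related Fields} 112, 1998.

\bibitem{Var04} S.~R.~S.~Varadhan. Large deviations for the asymmetric simple exclusion process. In \emph{Stochastic Analysis on Large Scale Interacting Systems}, Adv. Stud. Pure Math. 39, 2004.

\end{thebibliography}
\end{document}
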